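\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\phi}{\varphi}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\IC}{IC}
\newcommand{\ran}{r_{\mathrm{an}}}

\begin{document}
\title[Birch--Swinnerton-Dyer for elliptic $n$-folds]{The Birch--Swinnerton-Dyer conjecture for elliptic $n$-folds}
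\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finitely generated field. We prove the rank part of the Birch--Swinnerton-Dyer conjecture for every elliptic curve over $K$ that has transcendental $j$-invariant and is not defined over a subfield of transcendence degree one. In positive characteristic we also prove it for principally polarized abelian varieties of dimension $g\geq 4$ with maximal or nearly maximal variation. In characteristic zero we prove it for those with full monodromy and more than $g$ moduli.
\end{abstract}
\maketitle

\section{Introduction}\label{secInt}

The Birch--Swinnerton-Dyer conjecture predicts that the rank of an elliptic curve over a global field is the order of vanishing of its $L$-function at $s=1$. It is open both over $\Q$ and over $\F_q(t)$. It underlies the expectation that half of all elliptic curves have rank $0$ and half have rank $1$.

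Kloosterman \cite{Klo} found that this expectation does not carry over to the function field of a variety $V/\F_q$ of higher dimension. There the curves of rank zero have lower density at least $\zeta_V(3)^{-1}$ if $\dim V=2$, and density one if $\dim V\geq 3$. His argument treats the curves whose Weierstrass model has few singularities, and it leaves open what the rank of the other curves is. The expected answer is Tate's extension of the Birch--Swinnerton-Dyer conjecture to finitely generated fields \cite{Tate65}. We show that this conjecture can be proved as soon as the elliptic curve does not come from dimension one.

Let $K$ be a finitely generated field and let $A/K$ be an abelian variety. A \emph{model} is a regular integral separated scheme $U$ of finite type over $\Z$, with function field $K$, over which $A$ extends to an abelian scheme. Put $m=\dim U$ and
\[ L(U,A,s)=\prod_{x\in U\text{ closed}} \det\big(1-N(x)^{-s}\mathrm{Frob}_x \mid H^1(A_{\bar x},\Q_\ell)\big)^{-1}.\]
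The product converges for $\Re s>m+\frac12$. A change of model multiplies it by a function that has neither zeros nor poles for $\Re s>m-\frac12$. We say that \emph{BSD holds for $A/K$} if $L(U,A,s)$ continues meromorphically to $\Re s>m-\frac12$ and
\[ \ord_{s=m}L(U,A,s)=\rank A(K).\]

Let $k$ be a perfect field and $K/k$ a finitely generated extension. Call an elliptic curve $E/K$ \emph{primitive over $k$} if $j(E)$ is transcendental over $k$ and $E$ is not the base change of an elliptic curve over an intermediate field of transcendence degree one over $k$. If $k$ is the prime field we just say \emph{primitive}. The condition is mild. In characteristic different from $2$ and $3$, the curve $y^2=x^3+ax+b$ is primitive as soon as the divisors $a=0$ and $b=0$ meet transversally at one smooth point of the base (Lemma~\ref{lemCrit}).

\begin{theorem}\label{thmEll}
Let $K$ be a finitely generated field of any characteristic. Then BSD holds for every primitive elliptic curve over $K$.
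\end{theorem}

In positive characteristic this leaves only the classical conjecture. A curve that is not primitive is either isotrivial, and then BSD holds, or it comes from a global field, and then BSD for it is equivalent to BSD over a global field (Proposition~\ref{prpConst} and Corollary~\ref{corIso}).

There is also a geometric statement, whose analogue for elliptic surfaces is false: the rank of a primitive curve is a Betti number.

\begin{theorem}\label{thmGeom}
Let $U$ be a smooth irreducible variety over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. Let $E/U$ be an elliptic curve whose generic fiber is primitive over $k$. Then the Kummer map
\[ E(k(U))\otimes\Q_\ell\to H^1(U,V_\ell E)\]
is an isomorphism.
\end{theorem}

For a principally polarized abelian variety $A/K$ of dimension $g$, let $\var(A)\leq g(g+1)/2$ be the transcendence degree of its field of moduli over the prime field.

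\begin{theorem}\label{thmP}
Let $K$ be a finitely generated field of characteristic $p>0$, and let $A/K$ be a principally polarized abelian variety of dimension $g$. If
\[ \var(A)\geq \frac{g(g+1)}{2}-\left\lfloor \frac g2\right\rfloor+2,\]
then BSD holds for $A/K$. In particular, for $g\geq 4$ it holds for the generic principally polarized abelian variety over every finitely generated field of definition.
\end{theorem}

For $g=1$ the last sentence would be the classical conjecture for non-isotrivial elliptic curves over global function fields.

\begin{theorem}\label{thmZero}
Let $K$ be a finitely generated field of characteristic zero, and let $A/K$ be a principally polarized abelian variety of dimension $g$ whose geometric monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$. If $\var(A)>g$, then BSD holds for $A/K$.
\end{theorem}

This applies to the Jacobian of the generic curve, or of the generic hyperelliptic curve, of any genus $g\geq 2$, over every finitely generated field of definition.

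In positive characteristic BSD implies that the $\ell$-primary part of $H^1(U,A)$ is finite for every model $U$ and every $\ell\neq p$ (Lemma~\ref{lemAn}). The same then holds for the Tate--Shafarevich group, which is a subgroup. We mention two further consequences.

\begin{corollary}\label{corTate}
Let $X\to V$ be a morphism of smooth projective varieties over $\F_q$ whose generic fiber is a smooth curve of genus one with primitive Jacobian. Suppose that the Tate conjecture for divisors holds for $V$, for example that $V$ is rational. Then it holds for $X$, and the Brauer group of $X$ is finite. If $\dim X=3$, the Tate conjecture holds for $X$ in every codimension.
\end{corollary}

\begin{corollary}[Nagao's formula]\label{corNagao}
Let $A$ be an abelian variety over $K=\Q(t_1,\dots,t_d)$ as in Theorem~\ref{thmEll} or Theorem~\ref{thmZero}, and let $U$ be a model. Write $a(A_t)$ for the trace of Frobenius of the fiber at $t\in U(\F_p)$. Then
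\[ \rank A(K)=-\lim_{x\to\infty}\frac1x\sum_{p\leq x}\frac{\log p}{p^d}\sum_{t\in U(\F_p)}a(A_t).\]
\end{corollary}

The closest earlier work is that of Keller \cite{Kel}. He studies the conjecture for abelian schemes over projective bases of any dimension over $\F_q$, and his unconditional results concern constant and isoconstant abelian schemes. They extend Milne's theorem over curves \cite{Mil68}. Nagao's formula was deduced from Tate's conjectures by Rosen and Silverman \cite{RS} for elliptic surfaces, by Wazir \cite{Waz} for elliptic threefolds, and by Hindry, Pacheco and Wazir \cite{HPW} for general fibrations. Over $\C(s,t)$, Hulek and Kloosterman \cite{HK} express the rank through the Hodge structure of a singular hypersurface.

The proof of Theorem~\ref{thmEll} is short, since the hard work is done by the isogeny theorems of Zarhin and Faltings. An elliptic curve is isotrivial along the fibers of its $j$-map. If it is primitive, these fibers have positive dimension and the twist along them is nontrivial. Its points are then homomorphisms of abelian varieties, as in the construction of Tate and Shafarevich \cite{TS}. The corresponding fiber products with an elliptic surface also occur in Tankeev's work on the standard conjectures over $\C$ \cite{Tan}.

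Theorem~\ref{thmP} needs a different idea, because the moduli map may now be generically finite. We use generalized Hasse invariants to cut the base down to a supersingular locus of dimension at least two. There Tate's theorem provides sections, and a Lefschetz theorem shows that there are not too many. A count of $p$-adic classes then forces a multiple of each section to extend to the formal neighborhood, and from there to the whole base. The strategy is modeled on \cite{SGA2}. The use of $p$-adic classes to lift algebraic ones is in the spirit of \cite{Mor}. Theorem~\ref{thmZero} follows from the Lefschetz $(1,1)$ theorem and the Ax--Schanuel theorem, which is applied much as in the study of the Betti map \cite{ACZ}.

We obtain nothing new over global fields, and we do not discuss the leading coefficient of the $L$-function. The bound in Theorem~\ref{thmP} is probably far from what is accessible, but we could not bring it down to the bound of Theorem~\ref{thmZero}. In particular, it gives nothing for $g=2,3$.

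Section~\ref{secAn} collects the properties of the analytic rank in positive characteristic. Section~\ref{secJ} treats elliptic curves, Section~\ref{secSS} proves Theorem~\ref{thmP}, and Section~\ref{secZero} deals with characteristic zero.

\section{The analytic rank}\label{secAn}

We use two facts throughout. Let $J$ and $B$ be abelian varieties over a field $F$, with absolute Galois group $G_F$. If $F$ is finitely generated, then $V_\ell B$ is a semisimple $G_F$-module and
\begin{equation}\label{eqIsog} \Hom_F(J,B)\otimes \Q_\ell=\Hom_{G_F}(V_\ell J,V_\ell B).\end{equation}
This is due to Tate, Zarhin, Mori and Faltings; see \cite{Zar} and \cite[Chapter VI]{FW}. Secondly, for any $F$, if $J$ is the Jacobian of a smooth projective geometrically connected curve $C/F$, then the Albanese property gives an exact sequence
\begin{equation}\label{eqAlb} 0\to B(F)\otimes\Q\to B(F(C))\otimes \Q\to \Hom_F(J,B)\otimes \Q\to 0.\end{equation}

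In the rest of this section fields are finitely generated of characteristic $p$, and schemes are separated and of finite type over $\F_p$. We fix $\ell\neq p$, and a bar denotes base change to $\overline{\F}_p$. For a vector space $H$ with a Frobenius operator $\Phi$, let $\mu(H)$ be the dimension of the generalized eigenspace for the eigenvalue $1$. The function $L(U,A,s)$ is rational in $p^{-s}$, and we put
\[ \ran(A/K)=\ord_{s=m}L(U,A,s),\qquad \delta(A/K)=\ran(A/K)-\rank A(K).\]
Recall that $A(U)=A(K)$, since $U$ is regular.

\begin{lemma}\label{lemAn}
\begin{enumerate}
\item If $A$ is an abelian scheme over a reduced scheme $T$, then $A(T)$ is finitely generated and the Kummer map $A(T)\otimes\Q_\ell\to H^1(\overline T,V_\ell A)^\Phi$ is injective.
\item If $U$ is a model for $A/K$, then $\ran(A/K)=\mu(H^1(\overline U,V_\ell A))$. In particular $\delta(A/K)\geq 0$.
\item If $\delta(A/K)=0$, then $H^1(U,A)[\ell^\infty]$ is finite.
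\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $A(T)$ embeds in the product of the Mordell--Weil groups at the generic points, so it is finitely generated. The Kummer sequence gives
\begin{equation}\label{eqKum} 0\to A(T)\otimes\Z_\ell\to H^1(T,T_\ell A)\to T_\ell H^1(T,A)\to 0.\end{equation}
Since $H^0(\overline T,V_\ell A)$ has weight $-1$, we have $H^1(T,V_\ell A)=H^1(\overline T,V_\ell A)^\Phi$.

(2) Let $\mathcal H$ be the dual of $V_\ell A$, a lisse sheaf of weight $1$. By the trace formula, $\ran$ is the alternating sum of the multiplicities of $p^m$ as an eigenvalue on the groups $H^i_c(\overline U,\mathcal H)$, with odd $i$ counted positively. By \cite{WeilII} the weights of $H^i_c$ are at most $2m-1$ for $i\leq 2m-2$. The group $H^{2m}_c$ is pure of weight $2m+1$. So only $H^{2m-1}_c$ contributes, and it is dual to $H^1(\overline U,V_\ell A)(m)$.

(3) By (1), (2) and \eqref{eqKum} we have $T_\ell H^1(U,A)=0$. Moreover $H^1(U,A)[\ell]$ is a quotient of the finite group $H^1(U,A[\ell])$.
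\end{proof}

\begin{lemma}\label{lemExt}
The number $\delta(A/K)$ is additive in $A$ and invariant under isogeny. For a finite extension $K'/K$ we have $\delta(A/K)\leq\delta(A/K')$, with equality if $K'/K$ is purely inseparable. If $K'/K$ is separable of degree two and $A'$ is the corresponding twist of $A$, then
\[ \delta(A/K')=\delta(A/K)+\delta(A'/K).\]
\end{lemma}

\begin{proof}
The first statement is clear. Suppose that $K'/K$ is separable. Then Weil restriction preserves both the $L$-function (on a small enough model) and the Mordell--Weil group. The Weil restriction of $A_{K'}$ has $A$ as an isogeny factor, and in the quadratic case it is isogenous to $A\times A'$. Now use $\delta\geq0$.

If $K'/K$ is purely inseparable, then suitable models have the same closed points and residue fields, and a power of $p$ maps $A(K')$ into $A(K)$.
\end{proof}

\begin{proposition}\label{prpConst}
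Suppose that $F$ is algebraically closed in $K$, and let $B/F$ be an abelian variety. Then $\delta(B/K)=\delta(B/F)$.
\end{proposition}

\begin{proof}
By induction we may assume that $K/F$ has transcendence degree one. By Lemma~\ref{lemExt} we may make a finite purely inseparable extension of $F$. So we may assume that $K=F(C)$, with $C$ smooth, projective and geometrically connected. Let $J$ be the Jacobian of $C$ and $h=\rank\Hom_F(J,B)$.

Spread $C$ out to a smooth projective curve $\cC$ over a model $T$ for $B/F$. The Leray spectral sequence gives
\[ 0\to H^1(\overline T,V_\ell B)\to H^1(\overline\cC,V_\ell B)\to H^0(\overline T,\Hom(V_\ell J,V_\ell B)).\]
Frobenius acts semisimply on the last group, because $V_\ell J$ and $V_\ell B$ are semisimple $G_F$-modules. By \eqref{eqIsog} its fixed space is $\Hom_F(J,B)\otimes\Q_\ell$. By \eqref{eqAlb} this space is spanned by the images of Kummer classes of points of $B(K)$. Hence $\ran(B/K)=\ran(B/F)+h$. By \eqref{eqAlb} we also have $\rank B(K)=\rank B(F)+h$.
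\end{proof}

\begin{corollary}[cf.\ \cite{Mil68,Kel}]\label{corIso}
Suppose that over some finite extension of $K$ the abelian variety $A$ is isogenous to one defined over a finite field. Then $\delta(A/K)=0$. This holds in particular if $A$ is supersingular.
\end{corollary}

\begin{proof}
Over a finite field $\delta$ vanishes, so we can apply Lemma~\ref{lemExt} and Proposition~\ref{prpConst}. A supersingular abelian variety is geometrically isogenous to a power of a supersingular elliptic curve \cite{Oort74}.
\end{proof}

\section{The fibers of the $j$-map}\label{secJ}

Let $k$ be a perfect field, $K/k$ a finitely generated extension, and $E/K$ an elliptic curve whose invariant $j$ is transcendental over $k$. Let $F$ be the algebraic closure of $k(j)$ in $K$, and choose an elliptic curve $B/F$ with invariant $j$. Since $j\neq 0,1728$, the curve $E$ is the twist of $B_K$ by a character $\chi:G_K\to\{\pm1\}$. Let $K'/K$ be the extension cut out by $\chi$.

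\begin{lemma}\label{lemTwist}
The curve $E$ is primitive over $k$ if and only if $K'\neq K$ and $F$ is algebraically closed in $K'$.
\end{lemma}

\begin{proof}
A field of definition of $E$ of transcendence degree one contains $j$, so it lies in $F$. Hence $E$ fails to be primitive exactly when $\chi$ comes from a character of $G_F$.

Suppose $\chi\neq1$, and let $F'$ be the algebraic closure of $F$ in $K'$. The involution of $K'/K$ preserves $F'$ and has fixed field $F'\cap K=F$. So either $F'=F$, or $F'/F$ is separable of degree two and $K'=KF'$. The second case occurs exactly when $\chi$ comes from $G_F$.
\end{proof}

\begin{lemma}\label{lemCrit}
Suppose that the characteristic is not $2$ or $3$, and that $E$ is given by $y^2=x^3+ax+b$. If $a$ and $b$ are part of a regular system of parameters at some point of a smooth $k$-variety with function field $K$, then $E$ is primitive over $k$.
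\end{lemma}

\begin{proof}
Localize at the prime $(a,b)$, and let $v$ be the monomial valuation with $v(a)=2$ and $v(b)=3$. The residue of $a^3/b^2$ is transcendental over $k$. Hence the discriminant has valuation $6$, and $v$ is trivial on $k(j)$ and therefore on $F$. For a curve defined over $F$, the valuation of the discriminant would be divisible by $12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmEll} in positive characteristic]
By Lemma~\ref{lemTwist}, Proposition~\ref{prpConst} applies both to $K/F$ and to $K'/F$. Together with Lemma~\ref{lemExt} it gives
\[ \delta(E/K)=\delta(B/K')-\delta(B/K)=\delta(B/F)-\delta(B/F)=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corTate}]
We follow \cite{Tate65}. For a dense open subset $W$ of $X$ or of $V$ put
\[ \delta(W)=-\ord_{s=\dim W-1}\zeta_W(s)-\rank\Pic(W)+\rank\cO(W)^*.\]
Removing a prime divisor lowers both the order of the pole and $\rank\Pic-\rank\cO^*$ by one. Removing a subset of higher codimension changes neither. So $\delta(W)$ is unchanged when $W$ is shrunk.

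Let $E/K$ be the Jacobian of the generic fiber. For a small open subset $U\subset V$ we have $\cO(X_U)^*=\cO(U)^*$ and
\[ \zeta_{X_U}(s)=\frac{\zeta_U(s)\zeta_U(s-1)}{L(U,E,s)},\qquad \rank\Pic(X_U)=\rank\Pic(U)+1+\rank E(K).\]
Hence $\delta(X)=\delta(V)+\delta(E/K)=\delta(V)$.

For a smooth projective variety, the vanishing of $\delta$ is equivalent to the Tate conjecture for divisors and to the finiteness of the Brauer group \cite{Tate94,Mil86}. On a threefold the case of codimension two follows by the hard Lefschetz theorem.
\end{proof}

For Theorem~\ref{thmGeom} we need \eqref{eqIsog} over an algebraically closed field of constants. Results of this kind go back to \cite[4.4]{HodgeII} and \cite{Zar}. We include a proof that works in all characteristics.

\begin{lemma}\label{lemGeomIsog}
Let $F$ be finitely generated over an algebraically closed field $k$. Let $B/F$ be an elliptic curve with $j(B)\notin k$, and let $J/F$ be an abelian variety. Then \eqref{eqIsog} holds.
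\end{lemma}

\begin{proof}
Choose a normal finitely generated subring $R\subset k$ containing $1/\ell$, and a smooth $R$-scheme $T$ with geometrically connected fibers and a section, such that $T_k$ has function field $F$. We can arrange that $J$ and $B$ come from abelian schemes over $T$, and that $j(B)$ is non-constant on every fiber of $T$ over $R$. Let $k_0$ be the fraction field of $R$.

Put $M=\Hom_{G_F}(V_\ell J,V_\ell B)$. This is the space of invariants under the geometric fundamental group of $T_{k_0}$. Since $\pi_1(T_{k_0})\to\pi_1(T)$ is surjective, $M$ is a lisse sheaf on $T$, and it is the pullback of its restriction $M_0$ to the section. The image of $G_F$ is open in $\mathrm{SL}(T_\ell B)$ \cite{Igu}, so $V_\ell B$ is absolutely irreducible. Hence the evaluation map
\[ V_\ell J\to M^\vee\otimes V_\ell B\]
is a surjection of lisse sheaves on $T$.

Let $r$ be a closed point of $\operatorname{Spec}R$. Choose a closed point $x\in T$ above $r$ such that $B_x$ is ordinary, and let $\beta_1,\beta_2$ be its Frobenius eigenvalues. The arithmetic Frobenius at $x$ is semisimple on $V_\ell J$ and $V_\ell B$, hence on $M^\vee$. If $\alpha$ is an eigenvalue on $M^\vee$, then $\alpha\beta_1$ and $\alpha\beta_2$ are algebraic integers all of whose conjugates have absolute value $N(x)^{1/2}$. At every finite place one of the $\beta_i$ is a unit. So $\alpha$ is an algebraic integer all of whose conjugates have absolute value $1$, that is, a root of unity.

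Thus every Frobenius element has finite order on $M_0$. The group $\mathrm{GL}_n(\Z_\ell)$ has a torsion-free open subgroup, so these orders are bounded. By the Chebotarev density theorem \cite{Ser} the monodromy group of $M_0$ is a torsion group, and hence it is finite. After a finite extension of $k_0$, the space $M$ is therefore fixed by the Galois group of $k_0(T)$. Now apply \eqref{eqIsog} over this finitely generated field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmGeom}]
Let $K=k(U)$. By the Lang--N\'eron theorem $E(K)$ is finitely generated, so the Kummer map is injective. It remains to show that $\dim H^1(U,V_\ell E)\leq\rank E(K)$.

By Lemma~\ref{lemTwist} the field $F$ is algebraically closed in $K'$. As $F$ has transcendence degree one over a perfect field, $K'/F$ is regular. By the Bertini lemma of Zariski and Matsusaka \cite[\S10.5]{FJ}, we can enlarge $F$ inside $K$ so that $K'/F$ is regular of transcendence degree one. A finite purely inseparable extension changes neither the rank nor the \'etale cohomology. So we may assume that $K'=F(C)$, with $C$ a smooth projective geometrically connected curve. Let $J$ be its Jacobian and $\sigma$ the involution of $C$ given by $K'/K$. A minus sign will denote the $(-1)$-eigenspace of $\sigma$.

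Choose a $\sigma$-stable dense open subset $C^\circ\subset C$ that maps to $U$. The image of $\pi_1(C^\circ)$ has finite index in $\pi_1(U)$, so $H^1(U,V_\ell E)$ injects into $H^1(C^\circ,V_\ell B)^-$. In the exact sequence
\[ 0\to H^1(F,V_\ell B)\to H^1(C^\circ,V_\ell B)\to \big(H^1(C^\circ_{F^s},\Q_\ell)\otimes V_\ell B\big)^{G_F}\]
the involution acts trivially on the first term.

Since $k$ contains all roots of unity, $G_F$ acts on $H^1(C^\circ_{F^s},\Q_\ell)/H^1(C_{F^s},\Q_\ell)$ through a finite group. No nonzero vector of $V_\ell B$ is fixed by an open subgroup of $G_F$. So in the last term we may replace $C^\circ$ by $C$. With Lemma~\ref{lemGeomIsog} we obtain an injection
\[ H^1(U,V_\ell E)\hookrightarrow \Hom_{G_F}(V_\ell J,V_\ell B)^-=\Hom_F(J,B)^-\otimes\Q_\ell.\]
By \eqref{eqAlb} the right hand side has dimension $\rank B(K')^-=\rank E(K)$.
\end{proof}

\section{The supersingular locus}\label{secSS}

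We return to the conventions of Section~\ref{secAn}. Theorem~\ref{thmP} will follow from the next result.

\begin{theorem}\label{thmLef}
Let $S$ be an integral projective scheme of dimension $m$ over $\F_p$, and let $A$ be a polarized abelian scheme over an open subset $S^\circ\subset S$. Let $Z\subset S$ be the common zero locus of $c\leq m-2$ sections of an ample line bundle. Suppose that $Z\subset S^\circ$ and that all fibers of $A$ over $Z$ are supersingular. Then $\delta(A/K)=0$ for every finitely generated extension $K$ of $\F_p(S)$.
\end{theorem}

By Corollary~\ref{corIso} we may assume that $Z\neq S$. By Proposition~\ref{prpConst} we may assume that $K$ is finite over $\F_p(S)$, and by Lemma~\ref{lemExt} we are free to replace it by a finite extension. By \cite[Theorem 4.1]{dJ96} we may therefore assume that $K$ is the function field of a smooth projective scheme $Y^c$, with a generically finite surjection $\pi:Y^c\to S$, such that
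\[ D=\pi^{-1}(Z)_{\mathrm{red}}=\bigcup D_i\]
is a strict normal crossings divisor. Put $Y=\pi^{-1}(S^\circ)$. This is a model for $A/K$, and it contains the projective scheme $D$.

\begin{lemma}\label{lemLef}
The restriction map $H^1(\overline Y,V_\ell A)\to H^1(\overline D,V_\ell A)$ is an isomorphism.
\end{lemma}

\begin{proof}
We work over $\overline\F_p$ with coefficients in $\overline\Q_\ell$. By the decomposition theorem \cite{BBD} we have $R\pi_*\overline\Q_\ell[m]=P\oplus Q$ on $\overline{S^\circ}$. Here $P$ is perverse, and $Q$ is a sum of terms $\IC(\Sigma,\mathcal L)[-i]$ with $s=\dim\Sigma<m$.

Such a term has a nonzero stalk in degree $i-s$ at the generic point of $\Sigma$. The fiber of $\pi$ at that point has dimension at most $m-1-s$. Hence $i-s\leq 2(m-1-s)-m$, that is, $i\leq m-2-s$. By Verdier duality also $-i\leq m-2-s$. It follows that $Q$ is concentrated in degrees $\geq 2-m$, and so it does not contribute to cohomology in degree $1-m$.

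Let $\iota:S^\circ\to S$ be the inclusion and put $N=R\iota_*(P\otimes V_\ell A)$. By proper base change, the map in the lemma is
\[ H^{1-m}(\overline S,N)\to H^{1-m}(\overline Z,N).\]
The complex $N$ lies in perverse degrees $\geq0$. By Artin's vanishing theorem, $H^i_c(W,N)=0$ for $i<0$ and every affine open $W\subset\overline S$. Since $S\setminus Z$ is covered by $c$ affine open subsets, the Mayer--Vietoris sequence gives $H^i_c(\overline S\setminus\overline Z,N)=0$ for $i\leq -c$. This range includes $i=1-m$ and $i=2-m$.
\end{proof}

For a reduced scheme $T$ with an abelian scheme $A$, put
\[ \Sel(T)=\varprojlim H^1_{\mathrm{fppf}}(T,A[p^n]).\]
The torsion of $A(T)$ is finite. Hence an element of $\Sel(T)$ is the same as an isomorphism class of compatible systems $\xi=(\xi_n)$ of $A[p^n]$-torsors, or equivalently of extensions of $\Q_p/\Z_p$ by $A[p^\infty]$. For the same reason such a system has no nontrivial automorphisms. Sending $P$ to the system $([p^n]^{-1}P)$ defines an injection
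\[ \kappa:A(T)\otimes\Z_p\to\Sel(T).\]

\begin{proposition}\label{prpLift}
Let $\xi\in\Sel(Y)$ and $P_0\in A(D)$. Suppose that $\xi|_{D_i}=\kappa(P_0|_{D_i})$ for all $i$. Then $P_0$ extends to a section $P\in A(Y)$ with $\kappa(P)=\xi$.
\end{proposition}

\begin{proof}
Let $T$ be a scheme over $Y$. To give a section $P\in A(T)$ together with an isomorphism $\xi|_T\cong([p^n]^{-1}P)$ is to give $A[p^n]$-equivariant $T$-morphisms
\[ u_n:\xi_n|_T\to A\qquad(n\geq0)\]
such that $p\,u_{n+1}$ is the composite of $\xi_{n+1}\to\xi_n$ with $u_n$. The section is $P=u_0$. We are given such a system over each $D_i$. The systems agree over the reduced schemes $D_i\cap D_j$, because there are no automorphisms. As $D$ has normal crossings, they glue to a system over $D$.

We extend this system by Drinfeld's rigidity argument \cite[\S1.1]{Katz}. Let $T$ be an infinitesimal neighborhood of $D$ in $Y$. There is an integer $\nu$ such that $p^\nu$ kills the kernel of $A(T')\to A(T'\times_TD)$ for every $T$-scheme $T'$. Since $A$ is smooth, $u_{n+\nu}$ lifts locally on $\xi_{n+\nu}|_T$. After multiplication by $p^\nu$ the lift is independent of all choices. So we get a morphism $w:\xi_{n+\nu}|_T\to A$.

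This independence also gives $w(x+a)=w(x)+p^\nu a$ for $a\in A[p^{n+\nu}]$. Hence $w$ descends to an equivariant morphism $\xi_n|_T\to A$ that lifts $u_n$. It does not depend on $\nu$, so these lifts are compatible as $n$ and $T$ vary. We obtain a system $(u_n)$ over the formal completion $\widehat Y$ of $Y$ along $D$.

To algebraize it we use the property G3. A closed subset of an irreducible projective variety over an algebraically closed field is called G3 if every formal rational function along it is a rational function on the variety. By a theorem of Faltings \cite{Fal} (see also \cite{BPN}), the intersection of a variety of dimension $m$ with at most $m-1$ hyperplanes is G3. By \cite[(2.7)]{HM} the property passes to inverse images under proper surjections of irreducible varieties. So $\overline D$ is G3 in each component of $\overline{Y^c}$.

Now take a section over $\widehat Y$ of a projective $Y$-scheme. The ratios of its homogeneous coordinates are formal rational functions. They are therefore rational functions, and by Galois invariance they lie in $K$. So the section comes from a $K$-point.

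Applied to $u_0$, this gives $P\in A(K)=A(Y)$ extending $P_0$. Apply it next to $u_n$, viewed as a section of the finite $Y$-scheme of isomorphisms of torsors $\xi_n\cong[p^n]^{-1}P$. This scheme has a $K$-point, and hence a section, since $Y$ is normal. Therefore $\xi=\kappa(P)$.
\end{proof}

Next we need a supply of elements of $\Sel(Y)$. Let $T$ be a smooth integral scheme with an abelian scheme $A$. Let $\cD$ be the convergent $F$-isocrystal given by the first crystalline cohomology of the dual abelian scheme $A^\vee$. By \cite{Ete} it comes from an overconvergent $F$-isocrystal $\cD^\dagger$. Put
\[ M(T)=H^1_{\mathrm{rig}}(T/\Q_p,\cD^\dagger),\qquad \Phi=p^{-1}\cdot\text{Frobenius}.\]

\begin{lemma}\label{lemPadic}
The space $M(T)$ is finite dimensional, and $\mu(M(T))=\ran(A/\F_p(T))$. There is an injective linear map
\[ e:M(T)^\Phi\to\Sel(T)\otimes\Q,\]
compatible with pullback along morphisms of smooth schemes. It is bijective if $T$ is projective.
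\end{lemma}

\begin{proof}
Rigid cohomology with coefficients is finite dimensional and satisfies Poincar\'e duality \cite{KedFin}, the trace formula \cite{ELS} and the upper bound on weights \cite{KedWeil}. So the proof of Lemma~\ref{lemAn}(2) gives the first statement.

Let $\Ext^\dagger$ be the group of extensions of $\cO(-1)$ by $\cD^\dagger$ as overconvergent $F$-isocrystals. Let $\Ext$ be the corresponding group for convergent $F$-isocrystals. Extensions without Frobenius structure are classified by $H^1_{\mathrm{rig}}$ \cite{CLS}, and $\Phi-1$ is invertible on $H^0_{\mathrm{rig}}(T,\cD^\dagger)$ by weights. Hence $\Ext^\dagger=M(T)^\Phi$. The map $\Ext^\dagger\to\Ext$ is injective, because the forgetful functor on $F$-isocrystals is fully faithful \cite{KedFF}. It is bijective if $T$ is projective.

An element of $\Sel(T)$ gives, by Cartier duality, an extension of $A^\vee[p^\infty]$ by $\mu_{p^\infty}$. The contravariant Dieudonn\'e functor therefore defines a map $\Sel(T)\otimes\Q\to\Ext$. It remains to show that this map is bijective. Over the smooth scheme $T$, the Dieudonn\'e functor is an anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals \cite{dJ95}. Moreover, convergent $F$-isocrystals are the same as $F$-crystals up to isogeny and twist \cite[2.4.2]{Ber}. This gives injectivity.

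For surjectivity take a class in $\Ext$. After multiplying it by a power of $p$, we may assume that the underlying isocrystal comes from an extension $\mathcal E$ of the Dieudonn\'e crystal of $\mu_{p^\infty}$ by the Dieudonn\'e crystal $\cD_0$ of $A^\vee$. The operators $F$ and $V=pF^{-1}$ are integral on $\cD_0$ and on $\mathcal E/\cD_0$. Hence they are integral on $\cD_0+p^\nu\mathcal E$ for large $\nu$. This crystal is then a Dieudonn\'e crystal. Exactness for $p$-divisible groups can be checked on fibers, so it defines an element of $\Sel(T)$ that maps to $p^\nu$ times our class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLef}]
Let $r=\ran(A/K)$. On each $D_i$ the abelian scheme $A$ is supersingular, so Corollary~\ref{corIso} and Lemma~\ref{lemPadic} give $\rank A(D_i)=\mu(M(D_i))$. On the other hand we have
\[ A(D_i)\otimes\Q_p\hookrightarrow\Sel(D_i)\otimes\Q\cong M(D_i)^\Phi.\]
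So this injection is bijective, and every generalized eigenvector of $\Phi$ in $M(D_i)$ with eigenvalue $1$ is fixed by $\Phi$.

For $\beta\in M(Y)^\Phi$ we can therefore write $e(\beta)|_{D_i}=\kappa(P_i)$ with $P_i\in A(D_i)\otimes\Q_p$. The $P_i$ agree on $D_i\cap D_j$, because $\kappa$ is injective there. Since $A(D)$ is the kernel of $\prod A(D_i)\to\prod A(D_i\cap D_j)$, we obtain a linear map
\[ \rho:M(Y)^\Phi\to A(D)\otimes\Q_p.\]
Clearing denominators and torsion in Proposition~\ref{prpLift} gives the following statement.

\smallskip
$(*)$ \emph{If $\rho(\beta)\in A(D)\otimes\Q$, then there is a $P\in A(Y)\otimes\Q$ with $P|_D=\rho(\beta)$ and $\kappa(P)=e(\beta)$.}
\smallskip

We claim that $\rho$ is injective. If $\rho(\beta)=0$, then $(*)$ gives a $P$ with $P|_D=0$ and $\kappa(P)=e(\beta)$. By Lemma~\ref{lemLef} the $\ell$-adic Kummer class of $P$ vanishes. By Lemma~\ref{lemAn}(1) we get $P=0$, and hence $\beta=0$.

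Next suppose that $\beta=(\Phi-1)\gamma$ is fixed by $\Phi$, where $\gamma\in M(Y)$. Then $\gamma|_{D_i}$ is a generalized eigenvector with eigenvalue $1$, so it is fixed, and $\beta|_{D_i}=0$ for all $i$. Hence $\rho(\beta)=0$ and $\beta=0$. It follows that
\[ \dim M(Y)^\Phi=\mu(M(Y))=r.\]

Finally, Lemma~\ref{lemAn} and Lemma~\ref{lemLef} give
\[ \rank A(D)\leq\mu(H^1(\overline D,V_\ell A))=\mu(H^1(\overline Y,V_\ell A))=r.\]
So the injection $\rho$ is bijective and $\rank A(D)=r$. By $(*)$ the restriction map $A(Y)\otimes\Q\to A(D)\otimes\Q$ is then surjective. Therefore $\rank A(K)\geq r$, and $\delta(A/K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmP}]
By Lemma~\ref{lemExt} we may assume that $A$ has a level $n$ structure, with $n\geq3$ prime to $p$. Let $\cA$ be the corresponding Siegel moduli space over $\F_p$, of dimension $N=g(g+1)/2$. Let $\cA^*$ be its minimal compactification, on which the Hodge line bundle $\omega$ is ample.

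The Ekedahl--Oort strata \cite{Oort01} are indexed by the sequences $\phi(0)=0,\phi(1),\dots,\phi(g)$ with $\phi(i)-\phi(i-1)\in\{0,1\}$. Put $|\phi|=\sum\phi(i)\leq N$. We use two facts about them.
\begin{itemize}
\item The stratification extends to $\cA^*$, and boundary points have $\phi(1)=1$. The closure of the stratum $\phi$ adds only strata $\psi$ with $|\psi|<|\phi|$. On this closure there is a section of a power of $\omega$ whose non-vanishing locus is exactly the stratum. These are the generalized Hasse invariants of Boxer \cite[Chapter 6]{Box} and of Goldring and Koskivirta \cite{GK}.
\item If $\phi(\lceil g/2\rceil)=0$, then the stratum $\phi$ is supersingular \cite[\S4]{CO}.
\end{itemize}

Let $Z_e\subset\cA^*$ be the reduced closed union of the strata with $|\phi|\leq e$. If $|\phi|=e$, the Hasse invariant of $\phi$ vanishes on the complement of an open subset of $Z_e$. So a power of it extends by zero to $Z_e$. Take these powers of the same degree and add them. The resulting section has zero locus $Z_{e-1}$, and a power of it lifts to $\cA^*$ because $\omega$ is ample. By descending induction, $Z_e$ is the common zero locus of $N-e$ sections of a power of $\omega$.

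Take $e=\lfloor g/2\rfloor$. If $\phi(\lceil g/2\rceil)\geq1$, then $|\phi|\geq g-\lceil g/2\rceil+1>e$. Hence $Z_e$ is contained in $\cA$ and is supersingular. Let $S\subset\cA^*$ be the closure of the moduli point of $A$. Then $\dim S=\var(A)\geq N-e+2$. So Theorem~\ref{thmLef} applies with $S^\circ=S\cap\cA$ and $Z=S\cap Z_e$.
\end{proof}

\section{Characteristic zero}\label{secZero}

Let $K$ be finitely generated over $\Q$, and let $k$ be the algebraic closure of $\Q$ in $K$. Let $U$ be a smooth $k$-variety of dimension $d$ with function field $K$, over which $A$ extends to an abelian scheme. A model now has dimension $m=d+1$. We assume that $H^0(U_{\bar k},V_\ell A)=0$, which holds in Theorems~\ref{thmEll} and~\ref{thmZero}. By the Lang--N\'eron theorem, $\Lambda=A(K\bar k)\otimes\Q$ is then a finite dimensional representation of $G_k$ with finite image. Weights refer to the Frobenius elements at almost all primes of $k$.

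\begin{lemma}\label{lemZero}
Suppose that $H^1(U_{\bar k},V_\ell A)/(\Lambda\otimes\Q_\ell)$ has weights at least $1$. Then BSD holds for $A/K$. If $k=\Q$, the formula of Corollary~\ref{corNagao} holds.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the dual of $V_\ell A$ and put $H^i_c=H^i_c(U_{\bar k},\mathcal H)$. Spread $U$ out over an open subset of $\operatorname{Spec}\cO_k$, so small that $H^i_c$ is also the cohomology of every closed geometric fiber.

We have $H^{2d}_c=0$. By Poincar\'e duality $H^{2d-1}_c$ has $\Lambda^\vee\otimes\Q_\ell(-d)$ as a quotient, and the kernel has weights at most $2d-1$. The groups $H^i_c$ with $i\leq 2d-2$ also have weights at most $2d-1$. By the trace formula, the $L$-function of our model is
\[ L(\Lambda^\vee,s-d)^{-1}G(s),\]
where $L(\Lambda^\vee,s)$ is an Artin $L$-function and $G$ is an Euler product that converges absolutely for $\Re s>d+\frac12$. The Artin $L$-function is meromorphic, and its pole at $s=1$ has order $\dim\Lambda^{G_k}=\rank A(K)$. This proves BSD.

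For $k=\Q$ the same computation gives
\[ \sum_{t\in U(\F_p)}a(A_t)=-p^d\,\mathrm{tr}(\mathrm{Frob}_p\mid\Lambda)+O(p^{d-1/2}).\]
Nagao's formula follows from the Chebotarev density theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmEll} in characteristic zero]
The criterion of Lemma~\ref{lemTwist} is preserved when the constants are extended to $\bar k$, since $K'/F$ is regular. So $E/K\bar k$ is primitive over $\bar k$. By Theorem~\ref{thmGeom} the quotient in Lemma~\ref{lemZero} vanishes.
\end{proof}

Now let $A$ be as in Theorem~\ref{thmZero}. Note that $\var(A)>g$ forces $g\geq2$. Fix an embedding $k\subset\C$. Let $X^\circ$ be the total space of $A\to U$, and let $X$ be a smooth projective compactification. Write $[2]$ for multiplication by $2$ on $X^\circ$.

\begin{proposition}\label{prpForms}
There is no nonzero holomorphic $2$-form $\theta$ on $X_\C$ with $[2]^*\theta=2\theta$ on $X^\circ_\C$.
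\end{proposition}

\begin{proof}
Suppose that $\theta$ is such a form. Over a small polydisc $\Delta\subset U(\C)$, write $X^\circ$ as the quotient of $\Delta\times\C^g$ by the period lattice, with coordinates $z_i$ on $\C^g$. The pullback of $\theta$ is homogeneous of degree one in $z$. So it has the form $\sum dz_i\wedge\eta_i+\sum z_i\tau_i$, with holomorphic forms $\eta_i$ and $\tau_i$ on $\Delta$. Since $\theta$ is closed we get $\tau_i=d\eta_i$, that is, $\theta=d(\sum z_i\eta_i)$. Invariance under translation by a period $\gamma(t)$ says that $\sum\gamma_i\eta_i$ is closed.

Let $H=H^1(A_t,\C)$, trivialized over $\Delta$ by the Gauss--Manin connection. Identify the linear forms on $\C^g$ with the Hodge subspace $F^1_t\subset H$. We have shown that the $H$-valued form $\sum z_i\otimes\eta_i$ is closed. So there is a non-constant holomorphic map
\[ f:\Delta\to H\quad\text{with}\quad \operatorname{im}df_t\subset F^1_t\quad\text{for all }t.\]
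Choose a Hodge generic point $t_0$ at which both $f$ and the period map have maximal rank. Let $a$ be the rank of $f$ at $t_0$, so that $1\leq a\leq g$. Let $\Gamma$ be the germ at $t_0$ of the fiber of $f$, which has codimension $a$.

By the constant rank theorem, the image of $df_t$ is the same $a$-dimensional subspace $\Sigma\subset H$ for all $t\in\Gamma$. The period map therefore sends $\Gamma$ into the variety $\Omega$ of Lagrangian subspaces containing $\Sigma$. The codimension of $\Omega$ in the Lagrangian Grassmannian is
\[ \frac{g(g+1)}2-\frac{(g-a)(g-a+1)}2=\frac{a(2g-a+1)}2>a.\]

The Ax--Schanuel theorem \cite[Theorem 1.1]{BT} states the following. If an algebraic subvariety of the product of $U_\C$ with the compact dual of the period domain meets the graph of the period map in a component of larger than expected dimension, then the projection of this component lies in a proper weakly special subvariety of $U_\C$. We apply it to $U_\C\times\Omega$ and find that $\Gamma$ lies in such a subvariety.

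The Mumford--Tate group at $t_0$ is $\mathrm{GSp}_{2g}$, whose adjoint group is simple. So a proper weakly special subvariety through $t_0$ lies in a fiber of the period map. Hence the period map is constant on $\Gamma$, and $\var(A)\leq a\leq g$. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmZero} and Corollary~\ref{corNagao}]
Identify $A$ with its dual. By the Leray spectral sequence, $H^1(U_{\bar k},V_\ell A)$ is the eigenspace of $[2]^*$ on $H^2(X^\circ_{\bar k},\Q_\ell(1))$ for the eigenvalue $2$.

Let $W$ be the image of $H^2(X(\C),\Q(1))$ in $H^2(X^\circ(\C),\Q(1))$. It is the lowest step of the weight filtration, so it is stable under $[2]^*$. The quotient of $H^2(X^\circ_{\bar k},\Q_\ell(1))$ by $W\otimes\Q_\ell$ has weights at least $1$.

By Proposition~\ref{prpForms}, the $2$-eigenspace of $W$ consists of Hodge classes. These lift to Hodge classes on $X$. By the Lefschetz $(1,1)$ theorem, the eigenspace is therefore spanned by classes of line bundles on $X^\circ_{\bar k}$. Such a class vanishes on the fibers, since there $[2]^*$ acts on $H^2$ by $4$. So the line bundle defines a section of $\Pic^0(X^\circ/U)=A$, and its class is the Kummer class of this section.

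Thus the hypothesis of Lemma~\ref{lemZero} holds, which proves Theorem~\ref{thmZero}. We have now verified this hypothesis in both cases of Corollary~\ref{corNagao}, so the corollary follows as well.
\end{proof}

\end{document}
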